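\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\length}{\mathrm{length}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{Series-parallel graphs, ladders and Markov convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Euclidean distortion of every weighted series-parallel graph is comparable to its Markov $2$-convexity constant, extending the theorem of Lee, Naor and Peres on trees. We also show that no such result holds for planar graphs, even of treewidth three. The examples converge to a compact geodesic doubling space which is Markov $2$-convex, yet embeds into no Banach space with the Radon--Nikod\'ym property.
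\end{abstract}

\section{Introduction}

For metric spaces $X$ and $Y$, let $c_Y(X)$ be the infimum of $\|f\|_{\Lip}\|f^{-1}\|_{\Lip}$ over injective maps $f:X\to Y$. We abbreviate $c_{L_p}(X)$ to $c_p(X)$, and call $c_2(X)$ the Euclidean distortion of $X$. Graphs in this paper are finite and connected, have positive edge lengths, and carry the shortest path metric. The \emph{metric graph} $G_\R$ is obtained by turning each edge of $G$ into an interval of the same length.

Planar graphs on $N$ vertices have Euclidean distortion $O(\sqrt{\log N})$ \cite{Rao}. There are two classical reasons why their distortion can be unbounded: binary trees \cite{Bou}, and diamond or Laakso graphs \cite{NR,Laa,LP}. Lee, Naor and Peres \cite{LNP} introduced an invariant, Markov convexity, and proved that it computes the Euclidean distortion of every tree up to a universal factor. They asked for a classification of the obstructions for planar graphs \cite[Problem 3]{LNP}. Mendel and Naor \cite{MN} then showed that Markov convexity detects the Laakso graphs too, and that it characterizes $p$-convexity of Banach spaces up to renorming. It also decides which lamplighter metrics embed into Hilbert space \cite{GRR}.

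Markov convexity is thus the natural candidate for an answer to the planar problem. There is a second reason to expect this. Planar graphs and doubling spaces have Markov type $2$ \cite{DLP}, and by Kwapie\'n's theorem \cite{Kwa} a Banach space which has Markov type $2$ and is Markov $2$-convex is isomorphic to a Hilbert space. We determine for which treewidths the candidate is correct.

\begin{theorem}\label{thm:threshold}
For an integer $k\ge1$ the following are equivalent.
\begin{enumerate}
\item Every family of graphs of treewidth at most $k$ whose metric graphs are uniformly Markov $2$-convex has bounded Euclidean distortion.
\item The same holds for families of planar graphs of treewidth at most $k$.
\item $k\le2$.
\end{enumerate}
\end{theorem}

Graphs of treewidth at most $2$ are exactly those with no $K_4$ minor. They are also called series-parallel graphs, and they include trees, outerplanar graphs, diamonds and Laakso graphs. For this class we solve the problem of \cite{LNP} with sharp bounds. For general planar graphs we exhibit a new kind of obstruction, but we do not obtain a complete classification.

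\subsection{Markov convexity and sharp bounds}

We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $A\approx B$ if also $B\lesssim A$. Subscripts indicate dependence of the constant. For a Markov chain $\{X_t\}_{t\in\Z}$, let $\widetilde X_t(u)$ be a copy which agrees with $X_t$ up to time $u$ and then proceeds independently.

\begin{definition}[\cite{LNP}, in the form used in \cite{MN}]
The Markov $q$-convexity constant $\Pi_q(X)$ of a metric space $(X,d)$ is the least $\Pi$ such that
\[
\sum_{j\ge0}\sum_{t\in\Z}\frac{\E\,d\big(f(X_t),f(\widetilde X_t(t-2^j))\big)^q}{2^{jq}}
\le\Pi^q\sum_{t\in\Z}\E\,d\big(f(X_t),f(X_{t-1})\big)^q
\]
for every Markov chain and every map $f$ from its state space to $X$. If $\Pi_q(X)<\infty$, then $X$ is Markov $q$-convex.
\end{definition}

A Banach space is $q$-convex if its modulus of convexity has power type $q$. Such spaces are Markov $q$-convex, and $\Pi_q(X)\le c_Y(X)\Pi_q(Y)$ always \cite{LNP,MN}. In particular $\Pi_{\max\{p,2\}}(X)\lesssim_p c_p(X)$ for $1<p<\infty$. Our first result reverses this inequality.

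\begin{theorem}\label{thm:sp}
Let $G$ have no $K_4$ minor, let $1<p<\infty$, and put $q=\max\{p,2\}$. Then
\[
c_p(G)\approx_p\Pi_q(G_\R)\approx_p c_2(G)^{2/q}.
\]
\end{theorem}

Every uniformly convex space has an equivalent $q$-convex norm for some $q$ \cite{Pis}. Hence a family of series-parallel graphs which embeds with bounded distortion into some uniformly convex space also does so into Hilbert space. Moreover, since $c_2$ can be computed by semidefinite programming \cite{LLR}, the $L_p$ distortion of a series-parallel graph can be approximated in polynomial time, within a factor depending only on $p$.

Planar graphs behave differently.

\begin{theorem}\label{thm:planar}
For infinitely many $N$ there is an unweighted planar graph $G$ on $N$ vertices, with maximum degree $3$ and treewidth at most $3$, such that $G_\R$ has doubling constant $O(1)$ and
\[
\Pi_2(G_\R)\lesssim1,\qquad c_2(G)\gtrsim\Big(\frac{\log N}{\log\log N}\Big)^{1/4}.
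\]
\end{theorem}

\begin{theorem}\label{thm:limit}
There is a compact geodesic doubling space which is Markov $2$-convex and has no bi-Lipschitz embedding into any Banach space with the Radon--Nikod\'ym property. For every $r\ge2$ there is also a compact geodesic doubling Markov $2$-convex space which embeds into $L_q$ for all $q>r$, but into no $r$-convex space. All these spaces are limits of planar metric graphs of treewidth at most $3$.
\end{theorem}

By \cite{DLP} these spaces have Markov type $2$. So the analog of Kwapie\'n's theorem suggested above fails for geodesic doubling spaces. (For arbitrary metric spaces it fails trivially, since the square root of any metric has both properties.) The closest earlier example is the Heisenberg group. It is geodesic and doubling, embeds into no space with the Radon--Nikod\'ym property, and is Markov $4$-convex \cite{Li,Ost}. However, it is not Markov $q$-convex for any $q<4$ \cite{Li}, so Markov convexity does detect that it is non-Euclidean. For doubling spaces whose embeddability into $L_q$ depends on $q$, see \cite{LN,BGN}.

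We prove Theorem~\ref{thm:sp} by assigning to each scale a weight function on the graph, and applying the single-scale embedding of Klein, Plotkin and Rao \cite{KPR,Rao} to the reweighted graph. The task is to keep the sum of the weights small. Section~\ref{sec:graded} treats graphs in which all source-sink paths have equal length. At each junction one arm can be left without weight, and the difficulty is that paths of different lengths prefer different arms. We settle this conflict with the minimax theorem and a concave potential. A truncation in the spirit of Matou\v sek's tree embedding \cite{Mat} then turns averaged bounds into pointwise ones. Section~\ref{sec:blocks} splits a general graph into pieces of this type and joins their embeddings using the strong colorings of \cite{LNP}. The splitting uses nested ear decompositions \cite{Epp}, and a distinction between tight and slack ears similar to one in \cite{GNRS}.

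The examples of Section~\ref{sec:ladders} are iterated ladders whose width oscillates between $1$ and about $m$ over stretches of length $m^2$. These proportions imitate the separation of parallel lines in the Heisenberg group. An embedding of distortion much less than $m$ must bend the rails at every level. A Markov chain, on the other hand, can exploit the two rails only by crossing a rung, and the length of the rung pays for the resulting drift. The recursive format comes from \cite{Laa,LP}, and the use of martingales of difference quotients is standard \cite{Pis2}. Nearby parallel curves also drive the non-embedding results for slit carpets in \cite{DE,EJ}.

\subsection{Some open problems}

\noindent{\bf Problem 1.} Suppose that a family of planar graphs embeds with bounded distortion into a $2$-convex Banach space. Must it have bounded Euclidean distortion? This is true for series-parallel graphs and for the ladders constructed here.

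\medskip
\noindent{\bf Problem 2.} Does every planar graph on $N$ vertices satisfy $c_2(G)\lesssim\Pi_2(G_\R)(\log N)^{1/4}$?

\medskip
\noindent{\bf Problem 3.} For which minor-closed families does Theorem~\ref{thm:sp} hold?

\section{Distortion bounds for graded graphs}\label{sec:graded}

\subsection{Three general tools}

Throughout, $2\le q<\infty$. We use Markov convexity in the following continuous form. Let $\omega:\R\to X$ be chosen at random from finitely many $1$-Lipschitz paths, each constant outside a bounded interval. Let $\omega^t$ agree with $\omega$ up to time $t$ and be conditionally independent afterwards. The history of $\omega$, observed at multiples of $2^{-j}$, is a Markov chain. Letting $j\to\infty$ gives
\begin{equation}\label{eq:cont}
\sum_{s\in2^\Z}\int_\R\frac{\E\,d(\omega(t+s),\omega^t(t+s))^q}{s^q}\,dt\le\Pi_q(X)^q\,\E\,\length(\omega).
\end{equation}
Note also that $\Pi_q(X)\ge1$ if $X$ has two points, as is seen from a chain with one random step.

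Next, let $o_L:[0,L]\to\R^2$ go once around a circle of length $L$ at unit speed, starting at $0$. Given some edges of a metric graph $X$, let $Z$ be the complement of their interiors. Define $U:X\to\ell_2$ to be $0$ on $Z$, and to map each chosen edge, of length $L$, by $o_L$ into its own pair of coordinates. Then $U$ is $1$-Lipschitz and
\begin{equation}\label{eq:U}
\|U(x)-U(y)\|\gtrsim\min\{d(x,y),\ d(x,Z)+d(y,Z)\}.
\end{equation}
This implies $c_p(G_\R)\lesssim c_p(G)$. Indeed, extend a non-contracting $D$-Lipschitz embedding $f$ of $G$ affinely over the edges, choose all the edges in the definition of $U$, and use $f\oplus DU$.

Finally, for a Borel function $w:X\to[0,1]$ let $d_w(x,y)$ be the infimum of $\int_\sigma w$ over paths $\sigma$ from $x$ to $y$.

\begin{lemma}\label{lem:weights}
Let $X$ be the metric graph of a graph with no $K_4$ minor. Suppose that $w_\rho:X\to[0,1]$, $\rho\in2^\Z$, satisfy $\sum_\rho w_\rho\le M$ almost everywhere. For every $\kappa>0$ there is an $M^{1/q}$-Lipschitz map $F$ from $X$ into an $L_q$ space such that
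\[
d_{w_\rho}(x,y)\ge\kappa\rho\quad\Longrightarrow\quad\|F(x)-F(y)\|\gtrsim\kappa\rho.
\]
\end{lemma}

\begin{proof}
By taking ultraproducts it suffices to define $F$ on a finite set, which after subdivision consists of vertices. On the vertices, $d_{w_\rho}$ is again the path metric of a graph with no $K_4$ minor, once edges of length zero are contracted. By \cite{KPR,Rao} (see also \cite[Section 3.3]{DLP}) there is a random real function $\phi_\rho$, always $1$-Lipschitz for $d_{w_\rho}$, with $\E|\phi_\rho(x)-\phi_\rho(y)|^2\gtrsim(\kappa\rho)^2$ whenever $d_{w_\rho}(x,y)\ge\kappa\rho$. Regard $\phi_\rho$ as a map into $L_q$ and put $F=\bigoplus_\rho\phi_\rho$. For a geodesic $\sigma$ from $x$ to $y$, Minkowski's inequality gives $\|F(x)-F(y)\|\le\int_\sigma(\sum_\rho w_\rho^q)^{1/q}\le M^{1/q}d(x,y)$.
\end{proof}

\subsection{The branching number}

A two-terminal series-parallel graph is built from single edges by repeatedly joining two such graphs in series or in parallel. Call it \emph{graded} if the two parts of every parallel composition have the same source-sink distance. In the rest of this section $Y$ is the metric graph of a graded graph, with a fixed construction, scaled so that its source-sink distance is $1$. The \emph{height} $\tau:Y\to[0,1]$ is the distance from the source. A path is \emph{monotone} if $\tau$ is injective on it, and a \emph{path over $I$} is a monotone path whose set of heights is $I$.

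A \emph{fork} $P$ is a parallel composition occurring in the construction. It has two \emph{branches} and two terminals. Let $I_P$ be the open interval between the heights of its terminals. A path can leave a branch only through a terminal, and every point of the branch is joined to both terminals by monotone paths. Any two points of $Y$ either lie on a monotone path, or are interior to different branches of a fork.

Say that $P$ \emph{covers} a closed interval $I$ if $I\subset I_P$. Two forks covering $I$ are either nested, or lie in different branches of a third such fork. So the forks covering $I$ form a binary decision tree. Its leaves partition the paths over $I$ into classes, which we call the \emph{cells over $I$}. Paths in different cells over $I$ are disjoint.

Dyadic intervals will be closed and contained in $[0,1]$. If $I$ is dyadic and $0\notin I$, let $I^-$ be the preceding dyadic interval of the same length. A \emph{junction} $Z$ is a cell over $I^-\cup I$, and we set $|Z|=|I|$. Its \emph{arms} are the cells over $I$ containing the restrictions of its paths. They are separated from each other by forks which cover $I$ but not $I^-\cup I$; we call these the \emph{forks of $Z$}. Their sources have heights in $[\min I^-,\min I)$. Thus a fork belongs to at most one junction of each length. We write $Z\prec J$ if $I^-\cup I\subset J$.

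Let $\mu$ be a measure of total mass $\|\mu\|$ on the paths over a dyadic interval $J$. For an arm, junction, branch or fork $K$, let $\mu(K)$ be the mass of the paths which run through $K$ for a positive length. Here we consider only junctions $Z\prec J$, their arms, and forks with $I_P\cap J\ne\emptyset$. If $P$ is an outermost fork inside a branch $Q$, then $\mu(P)=\mu(Q)$. The mass of a cell is that of the last branch leading to it in the decision tree, or $\|\mu\|$ if the tree is trivial. With the convention $0/0=0$, put
\[
\Gamma(\mu,Z)=\mu(Z)-\sum_{K\text{ arm of }Z}\frac{\mu(K)^2}{\mu(Z)}.
\]

\begin{definition}
The \emph{branching number} $\beta(Y)$ is the least $\beta$ such that for every dyadic $J$ and every measure $\mu$ on the paths over $J$,
\[
\sum_{Z\prec J}|Z|\,\Gamma(\mu,Z)\le\beta\,|J|\,\|\mu\|.
\]
\end{definition}

\begin{lemma}\label{lem:beta}
Let $d\le d_Y$ be a metric on $Y$ such that $d(x,y)\ge\dist(\tau(x),\partial I_P)$ whenever $x,y$ have equal height and lie in different branches of a fork $P$. Then $\beta(Y)\le2\cdot8^q\,\Pi_q(Y,d)^q$.
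\end{lemma}

\begin{proof}
Assume $\|\mu\|=1$. Let $\omega$ be the random path over $J$, parametrized by height, which takes the branch $Q$ of a fork $P$ with probability $\mu(Q)/\mu(P)$, independently for different forks. Every branch, and hence every cell, has the same mass under $\omega$ as under $\mu$.

Let $I^-\cup I\subset J$, put $s=2|I|$, and let $t+s$ lie in the middle half of $I$. Then $t<\min I^-$, so $\omega$ and $\omega^t$ make independent choices at the forks of any junction $Z$ over $I^-\cup I$. If both pass through $Z$, they take different arms with probability $\Gamma(\mu,Z)/\mu(Z)$. If only $\omega$ does, they certainly lie in different cells over $I$. When the cells differ, the distance at time $t+s$ is at least $|I|/4$. Thus these values of $t$ contribute at least $\frac12|I|\,8^{-q}\sum_Z\Gamma(\mu,Z)$ to the left side of \eqref{eq:cont}. Now sum over $I$.
\end{proof}

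\subsection{Selecting arms}

Fix $n$. In this subsection we consider only dyadic intervals of length at least $2^{-n}$; no bound will depend on $n$. For a path $\gamma$ over $J\supset I$, let $K_I(\gamma)$ be its cell over $I$.

\begin{proposition}\label{prop:select}
There are $M\lesssim1+\beta(Y)$ and a function $\alpha$ from the cells over dyadic intervals to $[0,1]$ such that:
\begin{enumerate}
\item $\alpha(K)+\alpha(K')\ge1$ for distinct arms $K,K'$ of any junction;
\item $\sum_{I\subset J}|I|\,\alpha(K_I(\gamma))\le M|J|$ for every dyadic $J$ and every path $\gamma$ over $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will select one arm of each junction at random, and let $\alpha(K)$ be the probability that $K$ is not selected. This guarantees (1). In (2), the intervals $I$ containing $\min J$ contribute at most $2|J|$. For the other intervals we apply the minimax theorem to the finite game in which one player chooses the selection and the other chooses $(J,\gamma)$. It then suffices to show that for any measures $\mu_J$ on the paths over $J$, one for each dyadic $J$,
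\begin{equation}\label{eq:dual}
\sum_Z|Z|\,N(Z)\lesssim(1+\beta(Y))\sum_J|J|\,\|\mu_J\|,
\end{equation}
where
\[
N(Z)=\sum_{J\succ Z}\mu_J(Z)-\max_{K\text{ arm of }Z}\ \sum_{J\succ Z}\mu_J(K).
\]
We do this in three steps.

\begin{claim}\label{cl:mix}
We may assume that for each fork $P$, all the $\mu_J$ with $J\supset I_P$ divide their mass between the branches of $P$ in the same proportion.
\end{claim}

\begin{proof}
For a branch $Q$ of $P$ put $\theta(Q)=\sum_{J\supset I_P}\mu_J(Q)$, and define $\theta(P)$ likewise. Let $\mu'_J$ have mass $\|\mu_J\|$ and make independent choices at the forks. It takes $Q$ with probability $\theta(Q)/\theta(P)$ if $I_P\subset J$, and with probability $\mu_J(Q)/\mu_J(P)$ otherwise. (Use $\frac12$ when the denominator vanishes.)

If $I_P\not\subset J$, the same is true of every fork containing $P$, so $\mu_J'(Q)=\mu_J(Q)$. We also have $\sum_{J\supset I_P}\mu'_J(Q)=\theta(Q)$, by induction from the outermost forks inward. Indeed, these two identities for the branch immediately containing $P$ give $\sum_{J\supset I_P}\mu'_J(P)=\theta(P)$. Finally, if $P$ covers $I$, then every dyadic $J\supset I_P$ contains $I^-\cup I$. So replacing $\mu_J$ by $\mu_J'$ changes none of the sums defining $N(Z)$.
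\end{proof}

The function $\Psi(a,b)=ab/(a+b)$ is concave and homogeneous on $[0,\infty)^2$, hence superadditive. Put $\nu_J=\sum_{J'\supsetneq J}\mu_{J'}$, and for $Z\prec J$ define
\[
\Delta_J(Z)=\Psi(\mu_J(Z),\nu_J(Z))-\sum_{K\text{ arm of }Z}\Psi(\mu_J(K),\nu_J(K))\ge0.
\]

\begin{claim}\label{cl:telescope}
For every $J$ and $\rho$ we have $\sum_{Z\prec J,\ |Z|=\rho}\Delta_J(Z)\le\|\mu_J\|$.
\end{claim}

\begin{proof}
Define $\Delta_J(P)\ge0$ for a fork in the same way, with branches in place of arms. Then $\Delta_J(Z)$ is the sum of $\Delta_J(P)$ over the forks of $Z$, and each fork occurs for at most one $Z$ of length $\rho$. If $I_P\subset J$, then $\Delta_J(P)=0$ by Claim~\ref{cl:mix}. All other forks which occur cover the point $\max J$. The forks covering this point form a decision tree, over which $\Delta_J(P)$ telescopes to at most $\Psi(\|\mu_J\|,\|\nu_J\|)\le\|\mu_J\|$.
\end{proof}

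\begin{claim}\label{cl:conflict}
For every junction $Z$,
\[
N(Z)\lesssim\sum_{J\succ Z}\Big(\Gamma(\mu_J,Z)+\sqrt{|J|/|Z|}\ \Delta_J(Z)\Big).
\]
\end{claim}

\begin{proof}
List the intervals $J\succ Z$ as $J_0\subset J_1\subset\cdots$, write $\mu_i,\Delta_i$ for $\mu_{J_i},\Delta_{J_i}(Z)$, and let $\nu=\sum_i\mu_i$. There is a set $S$ of arms whose mass $s=\nu(S)$ satisfies $N(Z)/4\le s\le\nu(Z)/2$. Indeed, if one arm has at least half of the mass, take all the others. Otherwise some set of arms has between a quarter and a half of it.

Put $a_i=\mu_i(Z)$, $A_i=\sum_{l\ge i}a_l$, $p_i=\mu_i(S)/a_i$ and $r_i=\sum_{l\ge i}\mu_l(S)/A_i$. Then $r_0\le\frac12$, and
\[
e_i:=a_i|p_i-r_i|=A_{i+1}|r_i-r_{i+1}|.
\]
Merging the arms into $S$ and its complement can only decrease $\Delta_i$. Since $\Psi(a,b)=a-a^2/(a+b)$, the merged quantity is a weighted variance with two terms. Keeping the term of $S$ gives
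\[
\Delta_i\ge A_ir_i\Big(\frac{a_ip_i}{A_ir_i}-\frac{a_i}{A_i}\Big)^2=\frac{e_i^2}{A_ir_i},
\]
so $e_i\le\sqrt{s\Delta_i}$. Furthermore,
\[
\sum_ia_i|p_i-r_0|\le\sum_ie_i+\sum_ia_i\sum_{l<i}|r_l-r_{l+1}|=2\sum_ie_i.
\]
Multiply the inequality $p_i\le p_i(1-p_i)+p_ir_0+|p_i-r_0|$ by $a_i$ and sum. As $2a_ip_i(1-p_i)\le\Gamma(\mu_i,Z)$, we obtain
\[
s\le\tfrac12\sum_i\Gamma(\mu_i,Z)+\tfrac12s+2\sqrt s\sum_i\sqrt{\Delta_i}.
\]
Hence $s\lesssim\sum_i\Gamma(\mu_i,Z)+(\sum_i\sqrt{\Delta_i})^2$. The claim follows from Cauchy--Schwarz, because $|J_i|\ge2^i|Z|$.
\end{proof}

Multiply Claim~\ref{cl:conflict} by $|Z|$ and sum over $Z$. For each $J$, the first terms contribute at most $\beta(Y)|J|\|\mu_J\|$. By Claim~\ref{cl:telescope} the second terms contribute at most $\sum_{\rho\le|J|}\sqrt{\rho|J|}\,\|\mu_J\|\lesssim|J|\|\mu_J\|$. This proves \eqref{eq:dual}.
\end{proof}

\begin{theorem}\label{thm:graded}
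$c_q(Y)\lesssim(1+\beta(Y))^{1/q}$.
\end{theorem}

\begin{proof}
It suffices to embed a finite subset; take $n$ large in terms of its minimal distance. For a point $x$ of non-dyadic height, let $\alpha_\rho(x)=\alpha(K)$, where $K$ is the cell through $x$ over a dyadic interval of length $\rho$. Define
\[
w_\rho=\alpha_\rho\cdot\mathbf 1\Big\{\sum_{\rho'\le\rho}\alpha_{\rho'}\le2M\Big\}.
\]
Then $\sum_\rho w_\rho\le2M$. Let $\gamma$ be a path over a dyadic interval $I$ of length $\rho$. By Proposition~\ref{prop:select}(2) and Markov's inequality, the indicator equals $1$ on at least half of $\gamma$, so $\int_\gamma w_\rho\ge\alpha(K_I(\gamma))\rho/2$. Thus two paths in distinct arms of a junction of length $\rho$ have total weight at least $\rho/2$. Repeat the construction with source and sink interchanged, and replace $w_\rho$ by the maximum of the two weights. Now $\sum_\rho w_\rho\le4M$.

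Let $R=d_Y(x,y)$, suppose that $|\tau(x)-\tau(y)|\le R/8$, and take $\rho\in2^\Z\cap(R/16,R/8]$. We will show that $d_{w_\rho}(x,y)\ge\rho/2$. The theorem then follows by adding the coordinate $\tau$ to the map of Lemma~\ref{lem:weights}.

Let $\sigma$ be a simple path from $x$ to $y$. These points lie in different branches of a fork, so $\sigma$ visits a terminal joined to both by monotone paths. Its height differs from both $\tau(x)$ and $\tau(y)$ by at least $7R/16$. By symmetry assume that it is lower. Cut $\sigma$ at a lowest point $z$. The two halves start in different branches of a fork $P$ with source $z$, and both rise by at least $7R/16>2\rho$. At most one of them visits the sink of $P$, so $|I_P|>2\rho$.

Each half is monotone until it reaches its maximal height. Indeed, where it first turns downward it passes from one branch of some fork to the other, through the sink. It cannot leave the second branch, since the source of that fork has either been visited or is lower than $z$.

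Choose $I$ of length $\rho$ with $\tau(z)\in[\min I^-,\min I)$. Then $P$ covers $I$, and the two halves contain paths over $I$ in distinct arms of one junction. Therefore $\int_\sigma w_\rho\ge\rho/2$.
\end{proof}

\section{Characterizing the distortion: blocks and strong colorings}\label{sec:blocks}

In this section we prove Theorem~\ref{thm:sp}. Let $G$ have no $K_4$ minor, fix a vertex $o$, and let $X=G_\R$.

\subsection{Decomposition into graded blocks}

We first split $G$ into paths, called \emph{ears}. Suppose that $H$ is a connected subgraph with one or two attachment vertices; initially $H=G$, attached at $o$. If there is one attachment vertex, let $E$ be a shortest edge of $H$ at that vertex. If there are two, let $E$ be a shortest path in $H$ between them. Now recurse on the bridges of $E$ in $H$, that is, on its chords and on the components of $H-V(E)$ with their incident edges. The first ear of each bridge is a \emph{child} of $E$. Its \emph{base} is the subpath of $E$ spanned by the attachment vertices of the bridge, and may be a point. The base of the initial ear is $\{o\}$.

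Each bridge has at most two attachment vertices, and the attachment vertices of two bridges do not interlace. This is clear if $E$ is an edge. Otherwise $E$ and its own base form a cycle, and a violation would produce a $K_4$ minor. Since $E$ is a shortest path in $H$, each child is at least as long as its base.

Next, rescale the ears, parents before children. Let $b$ be the new length of the base of $E$. If $E$ has length less than $10b$, shrink it uniformly to length $b$ and call it \emph{tight}. Otherwise leave it unchanged and call it \emph{slack}. Distances change by a factor of at most $10$, and from now on $X$ carries the new metric $d$.

A \emph{block} $B$ consists of a slack ear and all ears descending from it through tight ears only. Since bases do not interlace, $B$ is a graded graph whose terminals are the ends of the slack ear. Let $d_B$ be its intrinsic metric and $\tau_B:B\to[0,L_B]$ its height. Let $\partial B$ be the set of attachment vertices. Either $\partial B$ consists of both terminals, and we call $B$ \emph{closed}, or it consists of the source alone. The blocks form a rooted tree whose root is not closed. The base of a non-root block $B$ is a monotone path in its parent, of length
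\[
b_B\le L_B/10.
\]
The union $X_B$ of $B$ and its descendants meets the other blocks only in $\partial B$.

Map each non-root block onto its base by an affine function of $\tau_B$, fixing $\partial B$. By composing these maps we can retract $X_B$ onto the union of any descending chain of blocks starting at $B$. On a block lying $k$ generations below the chain, the retraction multiplies lengths by at most $10^{-k}$. Write $r_B:X_B\to B$ for the retraction onto $B$ itself. It shows that paths in $X_B$ give no shortcuts between points of $B$. In particular, a path in $X_B$ joining the terminals has length at least $L_B$. It also shows that $d$ restricted to $B$ satisfies the hypothesis of Lemma~\ref{lem:beta}, after scaling by $1/L_B$. Hence
\begin{equation}\label{eq:betaB}
\beta(B)\lesssim_q\Pi_q(X)^q\qquad\text{for every block }B.
\end{equation}

Let $h=d(o,\cdot)$.

\begin{lemma}\label{lem:basic}
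Let $B$ be a child of the block $A$, let $x\in X_B$, and put $a=d(x,\partial B)$.
\begin{enumerate}
\item If a geodesic of $X$ of length $\ell$ runs inside $X_B$ from $\partial B$ to $x$, then $a\ge4\ell/5$.
\item $d(x,r_Ax)\le2a$ and $h(x)\ge h(r_Ax)+a/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in\partial B$ be nearest to $x$. If a path of length $\ell$ in $X_B$ joins the other point $z'$ of $\partial B$ to $x$, then $2\ell\ge\ell+a\ge L_B$, so $b_B\le\ell/5$. If this path is a geodesic then $\ell\le a+b_B$. This proves (1), the case of a geodesic from $z$ being trivial.

For (2), note that $d(z,r_Ax)\le a/10$. A geodesic from $o$ to $x$ last visits $\partial B$ at $z$ or at $z'$. In the first case $h(x)=h(z)+a$. In the second, $h(x)=h(z')+\ell\ge h(z)-b_B+\ell\ge h(z)+4a/5$.
\end{proof}

\subsection{The tree of terminals}

A \emph{state} is a pair $(B,z)$ with $z\in\partial B$. If $B$ has parent $A$, choose $z^-\in\partial A$ with $h(z)=h(z^-)+d_A(z^-,z)$, and join $(B,z)$ to $(A,z^-)$ by an edge of length $d_A(z^-,z)$. The states thus form a rooted tree $T$. Realizing each edge by a monotone path in $A$ gives a map $\iota:T_\R\to X$ which sends descending paths to geodesics.

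Following \cite{LNP}, an edge coloring of a rooted tree is \emph{$\delta$-strong} if each color class is a descending path, and at least half of the length of any path $\gamma$ between vertices lies in monochromatic subpaths of length at least $\delta\cdot\length(\gamma)$. We need the following result, which is the main step in the proof of \cite[Theorem 4.1]{LNP}.

\begin{theorem}[\cite{LNP}]\label{thm:LNP}
There are universal constants $\e,c\in(0,1)$ and $R_0>1$ with the following property. If $\delta<c$ and a finite rooted weighted tree has no $\delta$-strong coloring, then it has a subtree, with the inherited orientation, such that for some $H>0$:
\begin{enumerate}
\item every vertex has at most two children, and every root-leaf path has length in $[H,R_0H]$;
\item when a root-leaf path is cut at its branch points (the vertices with two children), the pieces of length at most $R_0\delta^cH$ have total length at least $\e H$.
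\end{enumerate}
\end{theorem}

The tree $T$ may have edges of length zero, but this is harmless. After contracting them, a subtree as above lifts back to $T$. So does a strong coloring: continue each color through the contracted edges it needs, and give the remaining edges new colors.

\begin{proposition}\label{prop:color}
If $\delta<c$ and $T$ has no $\delta$-strong coloring, then $\log(1/\delta)\lesssim_q\Pi_q(X)^q$.
\end{proposition}

\begin{proof}
Let $\omega$ descend the subtree of Theorem~\ref{thm:LNP} at unit speed, starting at time $0$, tossing a fair coin at each branch point, and stopping at a leaf. Put $\eta=R_0\delta^cH$, and let $N$ be a large universal constant. For $s>0$ and $t\ge0$, let $\mathcal E_t$ be the event that $\omega$ meets more than $N$ branch points during $(t,t+s]$ and does not stop before time $t+2s$.

A time window with at most $N$ branch points contains length at most $(N+1)\eta$ of the short pieces in (2). Integrate the length of short pieces in $(t,t+s]$ over those $t\ge0$ for which $\omega$ does not stop before $t+2s$. For every realization of $\omega$ this gives
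\[
s(\e H-3s)\le s\,|\{t:\mathcal E_t\text{ holds}\}|+R_0H(N+1)\eta.
\]
So there is a universal $C$ such that
\begin{equation}\label{eq:Et}
\int_0^{R_0H}\Pr[\mathcal E_t]\,dt\ge\frac{\e H}2\qquad\text{whenever }CN\eta\le s\le H/C.
\end{equation}

By Jensen's inequality, $\omega$ and $\omega^t$ both satisfy $\mathcal E_t$ with probability at least $\Pr[\mathcal E_t]^2$. Let $\zeta$ and $\widetilde\zeta$ be their $(N+1)$st branch points after time $t$. For almost every $t$, given the past, each possible value has probability $2^{-N}$.

For a given $\zeta$, at most $N+1$ possible values lie in the block of $\zeta$ or in one of its ancestors. Indeed, such a value other than $\zeta$ leaves the path to $\zeta$ at one of $N$ branch points. Each of these blocks has at most one state off that path. So if two values leave at the same branch point, one is an ancestor of the other, and they are equal. Hence, with probability at least
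\[
\Pr[\mathcal E_t]^2-2(N+1)2^{-N},
\]
both walks satisfy $\mathcal E_t$ and the blocks of $\zeta$ and $\widetilde\zeta$ are incomparable. In this case Lemma~\ref{lem:basic}(1) gives $d(\iota\omega(t+2s),\iota\omega^t(t+2s))\ge4s/5$.

By \eqref{eq:Et} and Cauchy--Schwarz, the displayed quantity has integral $\gtrsim H$ over $[0,R_0H]$ if $N$ is large enough. There are at least $c\log_2(1/\delta)-O(1)$ admissible values $s\in2^\Z$. Apply \eqref{eq:cont} to $\iota\omega$, using the history of $\omega$ as the Markov chain. Its right side is at most $\Pi_q(X)^qR_0H$, and the result follows.
\end{proof}

From now on let $\delta$ be the largest number in $(0,\frac12]$ for which $T$ has a $\delta$-strong coloring. Fix such a coloring, and put
\[
M=1+\log(1/\delta)+\max_B\beta(B).
\]
This number does not depend on $q$. By \eqref{eq:betaB} and Proposition~\ref{prop:color},
\begin{equation}\label{eq:M}
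M\lesssim_q\Pi_q(X)^q.
\end{equation}

We transfer the coloring to the tree of blocks. Give each state the color of the edge above it, and give the root a new color. Among the states of a block $A$ whose color continues to a child state, choose one whose color began in the earliest generation. The block of that child state is called \emph{heavy}. All other children of $A$ are \emph{light}.

\begin{claim}\label{cl:light}
Apart from its first state, each color has at most one state in a light block.
\end{claim}

\begin{proof}
Suppose that a color passes from $A$ to a light child, and later from $A'$ to a light child. The other state of $A'$ then has a color which began no later. This second color must occupy the other state of $A$, and continue into the same child of $A$ as the first. That child is therefore heavy, a contradiction.
\end{proof}

\begin{lemma}\label{lem:light}
There are $w_\rho:X\to[0,1]$ with $\sum_\rho w_\rho\lesssim M$ such that $d_{w_\rho}(x,\partial B)\gtrsim\rho$ whenever $B$ is light, $x\in X_B$ and $\rho\le d(x,\partial B)$.
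\end{lemma}

\begin{proof}
For a light block $C$, let $r_C^*$ be the retraction of $X_C$ onto the chain formed by $C$, its heavy child, the heavy child of that block, and so on. Put $g_C=d(r^*_C(\cdot),\partial C)$ on $X_C$, and $g_C=0$ elsewhere. Distinct chains have no block in common, so the slopes along edges satisfy $\sum_C|g_C'|\le\sum_{k\ge0}10^{-k}<2$. With $\theta=\delta/108$, define
\[
w_\rho=\frac12\sum_{C\text{ light}}|g_C'|\cdot\mathbf 1\{\theta\rho\le g_C\le\rho\}.
\]
Then $w_\rho\le1$ and $\sum_\rho w_\rho\lesssim\log(1/\theta)\lesssim M$.

We may assume that $x$ is not a vertex, so that it lies in a unique block $D$. Choose $z\in\partial D$ with $h(x)=h(z)+d_D(z,x)$. The path in $T$ to $(D,z)$, followed by a monotone path in $D$, gives a geodesic from $o$ to $x$. Let $B=C_0,\dots,C_{m-1}$ be the light blocks from $B$ down to $D$, and let $(C_i,y_i)$ be their states on this path. Put $y_m=x$, $\ell_i=d(y_i,y_{i+1})$ and $\Lambda=\sum_i\ell_i\ge\rho$. We claim that
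\begin{equation}\label{eq:long}
\sum_{i:\ \ell_i\ge\delta\Lambda/6}\ell_i\ge\Lambda/12.
\end{equation}
This is clear if $d_D(z,x)\ge\Lambda/2$. Otherwise the path in $T$ from $(B,y_0)$ to $(D,z)$ has length at least $\Lambda/2$, so its monochromatic subpaths of length at least $\delta\Lambda/2$ have total length at least $\Lambda/4$. By Claim~\ref{cl:light}, the states $(C_i,y_i)$ cut each of them into at most three parts. Taking the longest part of each proves \eqref{eq:long}.

Now let $\sigma$ be any path from $\partial B$ to $x$, and let $G_i$ be the maximum of $g_{C_i}$ on $\sigma$. Let $z_i$ be the last point of $\sigma$ in $\partial C_i$, put $z_m=x$, and let $\ell_i'$ be the distance from $z_i$ to $z_{i+1}$ within $X_{C_i}$. Both points are fixed by $r^*_{C_i}$. If, within $X_{C_i}$, the point of $\partial C_i$ nearest to $z_{i+1}$ is $z_i$, then $\ell_i'\le G_i$. Otherwise the retraction of $\sigma$ between these points passes through a point equidistant from the two terminals, so $L_{C_i}\le2G_i$. In both cases $\ell_i'\le3G_i$.

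Put $e_i=b_{C_i}$ if $y_i\ne z_i$, and $e_i=0$ otherwise. Then $\ell_i\le e_i+\ell_i'+e_{i+1}$. If $y_i\neq z_i$, the route $y_i\to y_{i+1}\to z_{i+1}\to z_i$ joins the terminals of $C_i$ inside $X_{C_i}$, so
\[
10e_i\le\ell_i+e_{i+1}+\ell_i'\le e_i+2(\ell_i'+e_{i+1}).
\]
Thus always $e_i\le\frac12(\ell_i'+e_{i+1})$. Since $e_m=0$, iteration gives $\ell_i\le\frac92\sum_{k\ge i}2^{i-k}G_k$. Consequently
\[
9\sum_k(G_k-\theta\rho)_+\ge\sum_i(\ell_i-9\theta\rho)_+\ge\Lambda/24\ge\rho/24,
\]
where we used \eqref{eq:long} and $9\theta\rho\le\delta\Lambda/12$. Each $g_{C_k}$ takes all values in $[0,G_k]$ on $\sigma$. Therefore $\int_\sigma w_\rho\ge\frac12\sum_k(\min\{G_k,\rho\}-\theta\rho)_+\gtrsim\rho$.
\end{proof}

\subsection{The embedding and the proof of Theorem~\ref{thm:sp}}

For $x,y$ in a block $B$ put $d^*_B(x,y)=\min\{d_B(x,y),\ d_B(x,\partial B)+d_B(y,\partial B)\}$.

\begin{lemma}\label{lem:blockmaps}
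There is an $O(M^{1/q})$-Lipschitz map $F$ from $X$ into an $L_q$ space such that $\|F(x)-F(y)\|\gtrsim d_B^*(r_Bx,r_By)$ for every block $B$ and all $x,y\in X_B$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:graded}, $(B,d_B)$ has a non-contracting $D$-Lipschitz embedding $f_B$ vanishing at the source, where $D\lesssim M^{1/q}$. If $B$ is closed, with sink $v$, replace it by
\[
\Big(f_B-\frac{\tau_B}{L_B}f_B(v)\Big)\oplus D\,o_{L_B}(\tau_B).
\]
This map is $O(D)$-Lipschitz and vanishes on $\partial B$. It separates $x,y\in B$ by $\gtrsim d_B(x,y)$ if their heights differ by at most $L_B/2$, and by $\gtrsim d_B(x,\partial B)+d_B(y,\partial B)$ otherwise. Compose it with $r_B$, extend by $0$ outside $X_B$, and take the direct sum over $B$. On any edge, the summand of the $k$th ancestor block has slope $O(10^{-k}D)$, which gives the Lipschitz bound.
\end{proof}

The map of a block identifies its two terminals. One more family of weights repairs this.

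\begin{lemma}\label{lem:width}
There are $w'_\rho:X\to[0,1]$ with $\sum_\rho w_\rho'\lesssim1$ and the following property. Let $x,y\in X_A$ and $R=d(r_Ax,r_Ay)>0$, and take $\rho\in2^\Z\cap(R/2,R]$. Then either $d_B^*(r_Bx,r_By)\ge R/10$ for $B=A$ or some ancestor $B$ of $A$, or $d_{w'_\rho}(x,y)\ge R/2$.
\end{lemma}

\begin{proof}
For a closed block $B$, let $W_B$ be the distance in $X$ between its terminals. Let $w'_\rho(x)$ be the largest $10^{-k}$ such that the block of $x$ lies $k\ge0$ generations below a closed block $B$ with $W_B\in[\rho/4,4\rho]$, or $0$ if there is no such $B$. Each $B$ is relevant to at most five values of $\rho$, so $\sum_\rho w_\rho'\le6$.

Let $A=A_0,A_1,\dots$ be the successive ancestors, and put $x_i=r_{A_i}x$ and $y_i=r_{A_i}y$. Assume that $d^*_{A_i}(x_i,y_i)<R/10$ for all $i$. Whenever $d(x_i,y_i)\ge R/10$, this forces $A_i$ to be closed, with $x_i$ and $y_i$ at total distance less than $R/10$ from its two different terminals. The points $x_{i+1},y_{i+1}$ are then at total distance less than $R/100$ from those terminals.

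This applies to $i=0$ and gives $|W_{A_0}-R|\le R/10$. As long as $W_{A_i}>R/2$ it applies to $i+1$ as well, and gives $|W_{A_{i+1}}-W_{A_i}|\le0.11R$. The root block is not closed, so there is a first $k$ with $|W_{A_k}-R|\ge R/2$. Moreover $W_{A_i}\in[\rho/4,4\rho]$ for all $i\le k$.

Retract a path $\sigma$ from $x$ to $y$ onto the chain of all the $A_i$. We obtain a path from $x_0$ to $y_0$ whose length inside $V=A_0\cup\dots\cup A_k$ is at most $\int_\sigma w_\rho'$. If it stays in $V$, this length is at least $R$. Otherwise it first leaves and last enters $V$ at points $z,z'\in\partial A_k$. Since $d(z,z')\in\{0,W_{A_k}\}$, its length inside $V$ is at least $d(x_0,z)+d(z',y_0)\ge|R-d(z,z')|\ge R/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp}]
Let $\Phi$ be the direct sum of $h$, the map of Lemma~\ref{lem:blockmaps}, and the maps which Lemma~\ref{lem:weights} associates with $(w_\rho)$ and $(w_\rho')$ for a small universal $\kappa$. Then $\|\Phi\|_{\Lip}\lesssim M^{1/q}$.

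Let $x,y\in X$; by continuity assume that they are not vertices. Let $A$ be the deepest block with $x,y\in X_A$. Put $a=0$ if $x\in A$, and otherwise $a=d(x,\partial B)$, where $B$ is the child of $A$ with $x\in X_B$. Define $b$ similarly for $y$, and assume $a\ge b$. Write $R=d(r_Ax,r_Ay)$ and $S=\|\Phi(x)-\Phi(y)\|$.

Lemmas~\ref{lem:blockmaps} and~\ref{lem:width} give $R\lesssim S$. If $b>0$, then $x$ and $y$ lie under different children of $A$. One of these is light, and every path from $x$ to $y$ meets its attachment vertices. So Lemma~\ref{lem:light} gives $b\lesssim S$. By Lemma~\ref{lem:basic}(2),
\[
S\ge h(x)-h(y)\ge a/2-R-2b,
\]
so $a\lesssim S$ too. Hence $d(x,y)\le2a+2b+R\lesssim S$.

We have shown that $c_q(X)\lesssim M^{1/q}$ for all $q\ge2$. Let $1<p<\infty$ and $q=\max\{p,2\}$. Since $L_2$ embeds isometrically into $L_p$, \eqref{eq:M} yields
\[
c_p(X)\lesssim M^{1/q}\lesssim_p\Pi_q(X)\lesssim_pc_p(X).
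\]
Thus all three quantities are comparable, and in particular $c_2(X)^2\approx M$. It remains to recall that $c_p(X)\approx c_p(G)$ and $\Pi_q(X)\approx\Pi_q(G_\R)$.
\end{proof}

\section{Markov convex ladders}\label{sec:ladders}

In this section, which does not use Section~\ref{sec:blocks}, we prove Theorems~\ref{thm:planar} and~\ref{thm:limit}.

\subsection{The construction}

Let $m\ge4$ be an integer, let $L$ be a positive multiple of $2m^2$, and put
\[
\lambda(t)=1+\frac{\dist(t,2m^2\Z)}m.
\]
The \emph{$(m,L)$-ladder} consists of two copies of $[0,L]$, the lower and upper \emph{rails}, joined at certain integers $t$ by \emph{rungs} of length $\lceil\lambda(t)\rceil$. We require a rung at each multiple of $m^2$, and that the gap following a rung at $t$ lie in $[\lambda(t)/2,3\lambda(t)]$. To arrange this, advance from each multiple of $m^2$ to the next by steps $\lfloor\lambda(t)\rfloor$, and merge a final incomplete step with the previous one. Since $\lambda$ is $\frac1m$-Lipschitz, the distance between the rails at any position $t$ is between $\lambda(t)$ and $32\lambda(t)$.

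Fix a finite or infinite sequence of such pairs $(m_k,L_k)$ with $\sum_k1/L_k\le1$. Put $\ell_0=1$ and $\ell_k=\ell_{k-1}/(L_k+2)$. Let $X_0=[0,1]$, regarded as a rail and as a single \emph{active} segment. To obtain $X_k$, divide each active segment of $X_{k-1}$ into $L_k+2$ segments of length $\ell_k$. Attach an $(m_k,L_k)$-ladder, scaled by $\ell_k$, by identifying its lower rail with the middle $L_k$ segments. We say that this ladder has \emph{level} $k$. The new active segments are the $L_k+2$ segments of the subdivision and the $L_k$ corresponding segments of the upper rail.

After scaling by $1/\ell_n$, the space $X_n$ is the metric graph of an unweighted graph of maximum degree $3$. It is planar, since each ladder can be drawn in a thin strip beside its segment. Its treewidth is at most $3$. Indeed, a ladder has a path decomposition with bags of size $3$. Add the first vertex of the lower rail to every bag, and append a bag consisting of the ends of the lower rail and the ends of the active segment. This decomposition can be attached to any bag containing the ends of that segment.

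Collapsing the ladders of level $k$ onto their lower rails is a $1$-Lipschitz retraction $X_k\to X_{k-1}$, which moves points by $O(m_k\ell_k)=O(\ell_{k-1})$. So the inclusions $X_{k-1}\subset X_k$ are isometric, and every $X_n$ lies within distance $O(\ell_k)$ of $X_k$. For an infinite sequence, the completion $X_\infty$ of $\bigcup_nX_n$ is therefore compact and geodesic. The composed retraction $\tau:X_n\to[0,1]$ is constant on rungs and isometric on rails.

For a ladder $\Lambda$ of level $k$, let $W_\Lambda(u)$ be $\ell_k$ times the value of $\lambda$ at the position corresponding to $\tau=u$. This function is $1/m_k$-Lipschitz and takes values in $[\ell_k,(m_k+1)\ell_k]$. Every path between the rails of $\Lambda$ uses one of its rungs, so the distance in $X_n$ between the rails at $u$ still lies between $W_\Lambda(u)$ and $32W_\Lambda(u)$.

\begin{lemma}\label{lem:doubling}
The spaces $X_n$, $n\le\infty$, are doubling with a universal constant.
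\end{lemma}

\begin{proof}
Consider a ball of radius $r$. Let $k$ be minimal such that $X_n$ is within distance $r/10$ of $X_k$. It suffices to cover a ball of radius $2r$ in $X_k$ by $O(1)$ sets of diameter $r/4$. This is clear if $k=0$. Otherwise $r\lesssim\ell_{k-1}$. As $X_{k-1}$ has degree at most $3$ and is made of edges of length $\ell_{k-1}$, the ball meets $O(1)$ of these edges and $O(1)$ ladders of level $k$. In each such ladder, $\tau$ ranges over an interval of length $O(r)$ on the ball. Rungs shorter than $r/20$ stay close to the rails. Longer rungs are spaced $\gtrsim r$ apart, so only $O(1)$ of them meet the ball. Finally, each rung or edge meets the ball in $O(1)$ intervals of length $O(r)$.
\end{proof}

\subsection{Markov convexity of the ladders}

Fix $n<\infty$. Let $U$ be the map of \eqref{eq:U}, with the rungs as the chosen edges, and put $\Phi=(\tau,U)$. This is an $O(1)$-Lipschitz map of $X_n$ into Hilbert space. For a ladder $\Lambda$, let $\chi_\Lambda:X_n\to[0,1]$ be $1$ on its upper rail and on everything subsequently attached to that rail, affine on its rungs, and $0$ elsewhere. This function is continuous.

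\begin{lemma}\label{lem:distance}
For $x,y\in X_n$,
\[
d(x,y)\lesssim\|\Phi(x)-\Phi(y)\|+W(x,y)+W(y,x),
\]
where $W(x,y)=\max\{W_\Lambda(\tau(x)):\chi_\Lambda(x)-\chi_\Lambda(y)\ge\frac12\}$ and $\max\emptyset=0$.
\end{lemma}

\begin{proof}
Let $x^*,y^*$ be nearest points to $x,y$ on the rails. By \eqref{eq:U} we may assume that $d(x,x^*)+d(y,y^*)\lesssim\|\Phi(x)-\Phi(y)\|$. The upper rails and $X_0$ form a tree, in which the parent of a rail is the rail to which its ladder is attached. Let $\mathcal R$ be the deepest common ancestor of the rails of $x^*$ and $y^*$. By symmetry it suffices to bound the distance from $x^*$ to the point of $\mathcal R$ with the same value of $\tau$.

Suppose $x^*\notin\mathcal R$, and let $\Lambda$, of level $k$, be the ladder attached to $\mathcal R$ on the way to $x^*$. The distance in question is $O(W_\Lambda(\tau(x))+\ell_k)=O(W_\Lambda(\tau(x)))$. We have $\chi_\Lambda(x^*)=1$ and $\chi_\Lambda(y^*)=0$. If $\chi_\Lambda(x)<\frac34$, then $x$ is on a rung of $\Lambda$ and $W_\Lambda(\tau(x))\le4d(x,x^*)$. If $\chi_\Lambda(y)>\frac14$, then similarly $W_\Lambda(\tau(x))\le4d(y,y^*)+|\tau(x)-\tau(y)|$. Otherwise $W_\Lambda(\tau(x))\le W(x,y)$.
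\end{proof}

\begin{theorem}\label{thm:ladderconvex}
$\Pi_2(X_n)\lesssim1$ for all $n\le\infty$.
\end{theorem}

\begin{proof}
The case $n=\infty$ follows from the others by composing with the retractions and using Fatou's lemma. So let $n<\infty$.

Divide each rung into eight equal parts. A \emph{crossing} $e$ of a path is a minimal time interval $I_e$ in which the path traverses one of these parts from end to end. Distinct crossings have disjoint interiors. If the rung has level $k$, write $\lambda_e$ for its length, and put $m_e=m_k$ and $T_e=m_k^2\ell_k$. The proportions of the ladder were chosen so that
\begin{equation}\label{eq:key}
T_e/m_e^2\le\lambda_e.
\end{equation}
For a path $\sigma$ define
\[
D(\sigma)=\max_{e\text{ a crossing of }\sigma}\Big(\lambda_e+\frac{\min\{\length(\sigma),T_e\}}{m_e}\Big).
\]
If $\sigma$ has a crossing in $\Lambda$, then $W_\Lambda\circ\tau\le D(\sigma)$ everywhere on $\sigma$.

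Let $\sigma,\widetilde\sigma$ start at the same point and end at $x,y$. If $|\chi_\Lambda(x)-\chi_\Lambda(y)|\ge\frac12$, then $\chi_\Lambda$ changes by at least $\frac14$ along one of the paths, which therefore has a crossing in $\Lambda$. Since $W_\Lambda$ is $1$-Lipschitz, Lemma~\ref{lem:distance} gives
\begin{equation}\label{eq:fork}
d(x,y)\lesssim\|\Phi(x)-\Phi(y)\|+D(\sigma)+D(\widetilde\sigma).
\end{equation}

\begin{claim}\label{cl:maximal}
Every path $\gamma:\R\to X_n$ with speed $v\in L_2(\R)$ satisfies
\[
\sum_{j\ge0}\sum_{t\in\Z}\frac{D(\gamma|_{[t-2^j,t]})^2}{4^j}\lesssim\int_\R v^2.
\]
\end{claim}

\begin{proof}
Bound each squared maximum by the sum of the squares, and consider the total contribution of one crossing $e$. Let $v_e$ be the supremum of the averages of $v$ over intervals containing $I_e$. At most $2^{j+1}$ of the windows $[t-2^j,t]$ contain $I_e$, and in each of them $\gamma$ has length between $\lambda_e/8$ and $2^jv_e$. So, up to a constant factor, $e$ contributes at most
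\[
\sum_{j:\ 2^jv_e\ge\lambda_e/8}2^{-j}\Big(\lambda_e^2+\frac{\min\{2^jv_e,T_e\}^2}{m_e^2}\Big)
\lesssim\lambda_ev_e+\frac{T_ev_e}{m_e^2}\le2\lambda_ev_e,
\]
by \eqref{eq:key}. Let $v^*$ be the uncentered Hardy--Littlewood maximal function of $v$. Then $v_e\le v^*$ on $I_e$, and $\lambda_e\le8\int_{I_e}v$. Hence $\sum_e\lambda_ev_e\le8\int vv^*\lesssim\int v^2$.
\end{proof}

Given a Markov chain mapped into $X_n$, join consecutive positions by geodesics of constant speed, fixing one geodesic for each pair of points. Apply \eqref{eq:fork} to the chain and its resampled copy on $[t-2^j,t]$. Square, divide by $4^j$, take expectations, and sum. The terms involving $\Phi$ are controlled by the Markov $2$-convexity of Hilbert space. The two terms involving $D$ have the same expectation, and are controlled by Claim~\ref{cl:maximal}.
\end{proof}

\subsection{Distortion bounds for the ladders}

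\begin{proposition}\label{prop:ladderdist}
For $n\le\infty$ we have $c_q(X_n)\lesssim1+(\sum_{k\le n}m_k^{-q})^{1/q}$. Conversely, suppose that $X_n$ embeds into a Banach space $Y$ with distortion $D$.
\begin{enumerate}
\item If $Y$ is $q$-convex, then $\sum_{k\le n:\ m_k\ge2D}m_k^{-q}\lesssim_{Y,q}D^q$.
\item If $n=\infty$ and $Y$ has the Radon--Nikod\'ym property, then each integer $m\ge2D$ occurs only finitely often in $(m_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the upper bound it suffices to take $n<\infty$. Add to $\Phi$ the map $(\psi_\Lambda)_\Lambda$ into $\ell_q$, where $\psi_\Lambda=\chi_\Lambda\cdot(W_\Lambda\circ\tau)$. Along a rung only one coordinate varies, with slope at most $1$. At a point of a rail at most one coordinate of each level $k$ varies, with slope at most $1/m_k$. If $\chi_\Lambda(x)-\chi_\Lambda(y)\ge\frac12$, then $\psi_\Lambda(x)-\psi_\Lambda(y)\ge\frac12W_\Lambda(\tau(x))-|\tau(x)-\tau(y)|$. The bound now follows from Lemma~\ref{lem:distance}.

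For the converse, let $f:X_n\to Y$ be non-contracting and $D$-Lipschitz. Choose random active segments $E_0,E_1,\dots$ as follows. Given $E_{k-1}$, pick one of its $L_k+2$ subsegments uniformly. If it lies on the lower rail of the new ladder, replace it with probability $\frac12$ by the corresponding segment of the upper rail. Call the result $E_k$. Let $V_k$ be the increment of $f$ along $E_k$, in the direction of increasing $\tau$, divided by $\ell_k$. Then $\|V_k\|\le D$.

In the ladder attached to $E_{k-1}$, let $\xi(i)$, $0\le i\le L_k$, be $\ell_k^{-1}$ times the difference between the values of $f$ at position $i$ on the upper and lower rails. Then $\|\xi(i)\|\le D$ at even multiples of $m_k^2$, and $\|\xi(i)\|\ge m_k$ at odd multiples. The two possible values of $V_k$ over $[i-1,i]$ differ by $\xi(i)-\xi(i-1)$. Therefore
\[
\big\|\E[V_k\mid E_{k-1}]-V_{k-1}\big\|=\frac{\|\xi(L_k)-\xi(0)\|}{2(L_k+2)}\le\frac D{L_k}.
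\]
Since $\sum_k1/L_k\le1$, the martingale which starts at $V_0$ and has differences $\Delta_k=V_k-\E[V_k\mid E_{k-1}]$ is bounded by $2D$. On the other hand, if $m_k\ge2D$, then
\[
\E\big[\|\Delta_k\|\ \big|\ E_{k-1}\big]\ge\frac{\sum_{i=1}^{L_k}\|\xi(i)-\xi(i-1)\|}{2(L_k+2)}
\ge\frac{L_k}{2(L_k+2)}\cdot\frac{m_k-D}{m_k^2}\ge\frac1{8m_k}.
\]
If $Y$ is $q$-convex, Pisier's martingale inequality \cite{Pis} gives $\sum_k\E\|\Delta_k\|^q\lesssim_{Y,q}D^q$, which proves (1). If $Y$ has the Radon--Nikod\'ym property, uniformly bounded martingales converge in $L_1(Y)$ \cite{Pis2}. Then $\E\|\Delta_k\|\to0$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Take $n=m^4$, $m_k=m$ and $L_k=2m^4$, and let $G$ be the unweighted graph whose metric graph is $X_n$ scaled by $1/\ell_n$. By Proposition~\ref{prop:ladderdist}(1), an embedding of $X_n$ into Hilbert space with distortion $D$ has either $D>m/2$ or $D^2\gtrsim n/m^2=m^2$. Thus $c_2(G)\approx c_2(X_n)\gtrsim m$. Each level multiplies the total length by $O(1)$, so the number of vertices satisfies $\log N\lesssim m^4\log m$. Hence $m^4\gtrsim\log N/\log\log N$. The remaining assertions follow from the construction, Lemma~\ref{lem:doubling} and Theorem~\ref{thm:ladderconvex}.
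\end{proof}

Theorems~\ref{thm:sp} and~\ref{thm:planar} together give Theorem~\ref{thm:threshold}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Take $X_\infty$ with $L_k=2^km_k^2$. It is compact, geodesic, doubling and Markov $2$-convex. For the first assertion, let $(m_k)$ take every integer value $m\ge4$ infinitely often, and apply Proposition~\ref{prop:ladderdist}(2). For the second, take $m_k=\lceil k^{1/r}\rceil+3$. Then $m_k\to\infty$, and $\sum_km_k^{-q}$ converges exactly when $q>r$. The upper bound and part (1) of Proposition~\ref{prop:ladderdist} complete the proof.
\end{proof}

\end{document}
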